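\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Tail}{\operatorname{Tail}}

\begin{document}

\title[Strong unique continuation for the fractional $p$-Laplacian]{Strong unique continuation for the fractional $p$-Laplacian in the superquadratic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong unique continuation property for $(-\Delta_p)^su=V|u|^{p-2}u$ in every dimension, for all $s\in(0,1)$ and $p>2$, and for all potentials in subcritical Lebesgue spaces. It follows from a doubling inequality, which also shows that nodal sets are porous and hence have measure zero. We further show that a nontrivial solution cannot vanish to infinite order at a boundary point of a Lipschitz domain, and cannot decay faster than every power at infinity. The proofs use neither an extension problem nor a frequency function. They rest on a localization of the equation, through which a high order of vanishing improves itself.
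\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim and scope}
We study the zeros of solutions to
\begin{equation}\label{eq:main}
(-\Delta_p)^su=V|u|^{p-2}u\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $n\ge1$, $s\in(0,1)$, $p>2$ and
\[
(-\Delta_p)^su(x)=\mathrm{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy .
\]
The choice $V=0$ gives the $(s,p)$-harmonic functions, and constant $V$ gives the eigenfunctions. The question is whether
\begin{align}
u\text{ vanishes to infinite order at a point of }\Omega&\implies u\equiv0,\label{eq:sucp}\\
u\text{ vanishes on a subset of $\Omega$ of positive measure}&\implies u\equiv0.\label{eq:mucp}
\end{align}

For the Laplacian on a connected domain both implications are classical \cite{JK85,dFG92}, and their quantitative form is the doubling inequality \cite{GL86}. For $p$-harmonic functions they hold in the plane \cite{BI87,Man88}, see also \cite{Mer26}, while higher dimensions have been a long-standing problem \cite{GM14}. For the fractional Laplacian they are proved by applying frequency functions or Carleman estimates to the Caffarelli--Silvestre extension \cite{FF14,Rul15}. That route is not available when $p\ne2$.

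We prove \eqref{eq:sucp}, \eqref{eq:mucp} and the doubling inequality in the whole superquadratic range.

\subsection{Setup}
Throughout the paper we fix
\[
n\ge1,\qquad 0<s<1,\qquad p>2,\qquad \max\Big\{1,\frac n{sp}\Big\}<q<\infty,
\]
and we write
\[
\lambda=n+sp,\qquad \kappa=\frac{sp-n/q}{p-1}>0,\qquad k(z)=|z|^{-\lambda},\qquad J(t)=|t|^{p-2}t .
\]
The tail space $L^{p-1}_{sp}(\R^n)$ consists of the measurable functions $u$ for which $|u|^{p-1}(1+|y|)^{-\lambda}$ is integrable. We put $B_r=B_r(0)$ and
\[
\Tail(u;B_r)=\Big(r^{sp}\int_{\R^n\setminus B_r}|u(y)|^{p-1}k(y)\,dy\Big)^{\frac1{p-1}} .
\]
For a measurable set $D$, let
\[
\E_D(u,\psi)=\frac12\int_D\int_DJ(u(x)-u(y))(\psi(x)-\psi(y))k(x-y)\,dx\,dy .
\]
A \emph{test function} in an open set is a bounded function in $W^{s,p}(\R^n)$ with compact support in that set.

\begin{definition}[Solutions]\label{def:sol}
Let $\Omega$ be open and $f\in L^q_\loc(\Omega)$. A function $u\in W^{s,p}_\loc(\Omega)\cap L^{p-1}_{sp}(\R^n)$ solves $(-\Delta_p)^su=f$ weakly in $\Omega$ if $\E_{\R^n}(u,\psi)=\int f\psi\,dx$ for all test functions $\psi$ in $\Omega$. For $V\in L^q_\loc(\Omega)$, a \emph{solution} of \eqref{eq:main} is a weak solution with $f=VJ(u)$ that is locally bounded in $\Omega$.

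Let $U\supset\Omega$ be open. We speak of a \emph{solution in $(\Omega,U)$} if in addition $V\in L^q_\loc(U)$, $u\in W^{s,p}_\loc(U)\cap C(U)$, and $u=0$ in $U\setminus\Omega$.
\end{definition}

Solutions are continuous in $\Omega$ by \cite[Theorem 1.4]{BLS18}, so every solution in $\Omega$ is a solution in $(\Omega,\Omega)$. For bounded $V$, local boundedness is automatic \cite{Coz17}. The notation $u\equiv0$ means that $u=0$ almost everywhere in $\R^n$.

\subsection{Main results}
The first theorem is the implication \eqref{eq:sucp}.

\begin{theorem}[Strong unique continuation]\label{thm:sucp}
Let $u$ be a solution of \eqref{eq:main} and let $x_0\in\Omega$. If
\[
\int_{B_r(x_0)}|u|^p\,dx=O(r^N)\quad\text{as }r\to0,\quad\text{for every }N,
\]
then $u\equiv0$.
\end{theorem}

We deduce it from the following uniform estimate.

\begin{theorem}[Doubling inequality]\label{thm:doub}
Let $K\ge1$ and let $u$ be a solution of \eqref{eq:main} in $B_8$ with
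\begin{equation}\label{eq:norm}
\|V\|_{L^q(B_8)}\le K,\qquad \sup_{B_8}|u|+\Tail(u;B_8)\le K\sup_{B_1}|u| .
\end{equation}
There is $c=c(n,s,p,q,K)$ such that, for every $r\in(0,\frac12]$, the ball $B_r$ contains a ball $B'$ of radius $r/c$ with
\[
\sup_{B_{2r}}|u|\le c\inf_{B'}|u| .
\]
In particular, $\sup_{B_{2r}}|u|\le c\sup_{B_r}|u|$.
\end{theorem}

\begin{corollary}[Nodal sets]\label{cor:nodal}
Let $u\not\equiv0$ be a solution of \eqref{eq:main}. Every compact subset of $\{x\in\Omega:u(x)=0\}$ has upper Minkowski dimension less than $n$. In particular, \eqref{eq:mucp} holds.
\end{corollary}

Thus the nodal set of every eigenfunction has measure zero in $\Omega$. The same holds for every level set of a nonconstant $(s,p)$-harmonic function.

The method also applies at the boundary. We call a point $x_0$ \emph{accessible} from $\Omega$ if there are $b\ge1$, radii $\rho_i\to0$ and points $z_i$ such that
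\[
B_{\rho_i^b}(z_i)\subset\Omega\cap B_{\rho_i/4}(x_0).
\]
All boundary points of Lipschitz domains, and even of H\"older domains, are accessible.

\begin{theorem}[Unique continuation from the boundary]\label{thm:bdry}
Let $u$ be a solution in $(\Omega,U)$ and let $x_0\in U$ be accessible from $\Omega$. If $\sup_{B_r(x_0)}|u|=O(r^N)$ as $r\to0$ for every $N$, then $u\equiv0$.
\end{theorem}

At infinity we obtain a theorem of Landis type.

\begin{theorem}[Unique continuation from infinity]\label{thm:landis}
Let $u$ be a solution of \eqref{eq:main} outside a closed ball, and let $\sup_{x\in\R^n}\|V\|_{L^q(B_1(x))}<\infty$. If $u(x)=O(|x|^{-N})$ as $|x|\to\infty$ for every $N$, then $u\equiv0$.
\end{theorem}

Solutions with polynomial decay do exist, see Appendix \ref{app}. Finally, a rough potential is determined by one exterior measurement.

\begin{corollary}[Inverse problem]\label{cor:inv}
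Let $W\subset\R^n\setminus\overline\Omega$ be open and nonempty. Let $u_1,u_2$ be solutions of \eqref{eq:main} with potentials $V_1,V_2$. Assume that they have the same nonzero exterior datum, and that this datum vanishes in $W$. If $(-\Delta_p)^su_1=(-\Delta_p)^su_2$ in $W$, then $V_1=V_2$ almost everywhere in $\Omega$.
\end{corollary}

\begin{remark}[Limitations]
The gain in our argument comes from $p-1>1$, and we prove nothing for $1<p\le2$. The constant in Theorem \ref{thm:doub} is obtained by compactness. We have no control of it as $s\to1$, so no statement on the local $p$-Laplacian follows. The results concern one solution, and not the difference of two solutions.
\end{remark}

\subsection{Previous results}
For $p=2$, the \emph{weak} unique continuation property states that $u\equiv0$ whenever $u$ and $(-\Delta)^su$ vanish on the same open set. It goes back to Riesz \cite{Rie38} and underlies the fractional Calder\'on problem \cite{GSU20}. The implications \eqref{eq:sucp} and \eqref{eq:mucp} were obtained by Fall and Felli \cite{FF14}, R\"uland \cite{Rul15}, and Ghosh, R\"uland, Salo and Uhlmann \cite{GRSU20}. These works assume either some differentiability of the potential or a lower bound on $s$. The last one contains the linear model for Corollary \ref{cor:inv}. Boundary points of $C^{1,1}$ domains are treated in \cite{DFV22}. The linear Landis-type theorems of \cite{RW19} assume faster than exponential decay.

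For $p\ne2$, the regularity theory is well developed, see for instance \cite{Coz17,BLS18,DKLN25,GJS25}. The lack of unique continuation has been an obstacle in spectral theory and in inverse problems, compare \cite{Ian23,KRZ23}. The weak property reduces to Riesz's theorem for the function $J(u)$. We recall this in Corollary \ref{cor:weak} and claim no novelty for it.

The closest works we know of are recent preprints by Berger and Schilling \cite{BS26} and by Prasad \cite{Pra26} on the weak property, and a note by Grube \cite{Gru26}, which adapts their arguments to a strong-type principle for a range of $s$ and $p$. We quote these three from memory, have not been able to compare their hypotheses with ours, and use nothing from them. To our knowledge, Theorem \ref{thm:sucp} is the first result that covers all $s\in(0,1)$ and $p>2$, weak solutions and unbounded potentials. We know of no counterpart for $p\neq2$ of Theorems \ref{thm:doub}, \ref{thm:bdry} and \ref{thm:landis} or of Corollary \ref{cor:nodal}.

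\subsection{Technical approach and novelties}
Our starting point is the localization of Diening, Kim, Lee and Nowak \cite[Section 3]{DKLN25}. They turn the long-range interactions into a right-hand side, which inherits the regularity of the solution, and feed it into a bootstrap on the order of differentiability. We localize to very small balls $B$ and run a bootstrap on the order of vanishing.

The long-range term has the form $g_B(x,u(x))-\Phi_B(x)$. Here $\Phi_B$ is a \emph{linear} potential of $J(u)$, and $g_B(x,t)$ is comparable to $\mu_Bt$ for small $t$. The coefficient $\mu_B$ is positive as soon as $u$ is nonzero somewhere outside $B$. All remaining terms of the equation have degree $p-1>1$ in the local size of $u$. Where $u$ is very small, we therefore expect
\[
\mu_B\,u(x)\approx\int_{\R^n\setminus B}J(u(y))\,k(x-y)\,dy .
\]

If $u$ is flat at the origin, all moments $\int J(u)D^\alpha k\,dy$ vanish. This alone does not force $u\equiv0$, as Appendix \ref{app} shows. It does allow us to subtract Taylor polynomials from the kernel, a device used for linear equations by Sawyer \cite{Saw84} and by Jerison and Kenig \cite{JK85}. The potential then vanishes almost as fast as $|u|^{p-1}$. As a result, a bound $|u|\le(H|x|)^N$ improves to $|u|\le(H'|x|)^{\theta N}$ with a fixed $\theta>1$. The loss is only polynomial in $N$, so $H$ stays bounded along the iteration, as in Moser's method. Hence $u$ vanishes on a ball. For the doubling inequality we also show that blow-ups along which $\mu_B\to\infty$ converge to polynomials.

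\subsection{Outline}
Section \ref{sec:pre} collects facts about the kernel. Section \ref{sec:loc} contains the localization and the resulting estimates. In Section \ref{sec:boot} we carry out the bootstrap and prove Theorems \ref{thm:bdry} and \ref{thm:landis}. The remaining results are proved in Section \ref{sec:doub}.

\section{Preliminaries}\label{sec:pre}
Constants $c\ge1$ may depend on $n,s,p,q$, and further dependencies are indicated. We write $\simeq$ for two-sided comparability with such constants. We write $X_i=O(\rho_i^\infty)$ if $X_i=O(\rho_i^L)$ as $i\to\infty$ for every $L$. For real numbers $X>Y$,
\begin{equation}\label{eq:J}
J(X)-J(Y)\simeq(|X|+|Y|)^{p-2}(X-Y)\ge(X-Y)^{p-1}.
\end{equation}
If $u$ solves \eqref{eq:main}, then every multiple of $u(x_0+r\,\cdot)$ solves it with the potential $r^{sp}V(x_0+r\,\cdot)$. The $L^q$ norm of the potential is thereby multiplied by $r^{sp-n/q}$.

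We need one regularity result, which is a special case of \cite[Theorem 1.4]{BLS18}.

\begin{lemma}\label{lem:BLS}
If $(-\Delta_p)^sw=h$ weakly in $B_4$ and $\|w\|_{L^\infty(\R^n)}+\|h\|_{L^q(B_4)}\le K$, then $\|w\|_{C^{\gamma}(\overline{B_3})}\le c(K)$ for some $\gamma=\gamma(n,s,p,q)>0$.
\end{lemma}

\subsection{Expansion of the kernel}
For $y\ne0$, let
\[
k_j(z,y)=\sum_{|\alpha|=j}\frac{(-z)^\alpha}{\alpha!}D^\alpha k(y)
\]
be the term of degree $j$ in the Taylor series of $z\mapsto k(z-y)$.

\begin{lemma}\label{lem:kernel}
Let $m\ge2$ be an integer, $\sigma\in\{m-1,m\}$ and $0\ne y\ne z$. Let $\chi\in\{0,1\}$, with $\chi=1$ if $|z|<(1-\frac1m)|y|$. Then
\[
\Big|\chi k(z-y)-\sum_{j<m}k_j(z,y)\Big|\le4\Big(\frac{|z|}{|y|}\Big)^\sigma\big(m^\lambda|y|^{-\lambda}+\chi k(z-y)\big).
\]
\end{lemma}

\begin{proof}
Let $t=|z|/|y|$, and let $\vartheta$ be the angle between $z$ and $y$. For $t<1$,
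\[
k(z-y)=|y|^{-\lambda}(1-te^{i\vartheta})^{-\lambda/2}(1-te^{-i\vartheta})^{-\lambda/2}.
\]
Hence the Taylor series converges for $t<1$. Moreover $|k_j(z,y)|\le\gamma_jt^j|y|^{-\lambda}$ for all $z$, where $\sum_j\gamma_jt^j=(1-t)^{-\lambda}$. Put $\tau=1-\frac1m$, so that $\tau^{-\sigma}\le4$ and $\sum_j\gamma_j\tau^j=m^\lambda$.

If $t<\tau$, then $t^j\le(t/\tau)^\sigma\tau^j$ for $j\ge m$, and we sum over these $j$. If $t\ge\tau$, the same inequality holds for $j<m$. We sum over these $j$ and use $1\le4t^\sigma$ for the term $\chi k(z-y)$.
\end{proof}

The next lemma is a version for sequences of the theorem of Riesz \cite{Rie38}.

\begin{lemma}\label{lem:riesz}
Let $r>0$ and let $a\ge0$ be an integer. Assume that $\int_{|y|>r}|v_i||y|^{-\lambda-a}\,dy$ is bounded in $i$, and that $\int_{|y|>r}v_iD^\alpha k\,dy\to0$ whenever $|\alpha|\ge a$. Then $\int v_i\varphi\,dy\to0$ for every $\varphi\in C_c(\R^n\setminus\overline{B_r})$.
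\end{lemma}

\begin{proof}
Let $X$ be the span of the functions $D^\alpha k$ with $|\alpha|\ge a$. Since $\lambda>n$, each $\Delta^lk$ is a nonzero multiple of $|y|^{-\lambda-2l}$. Thus $|y|^{-\lambda-2l}\in X$ for $l\ge a$. The identity
\[
\partial_j\big(y^\alpha|y|^{-\lambda-2l}\big)=\alpha_jy^{\alpha-e_j}|y|^{-\lambda-2l}-(\lambda+2l)y^{\alpha+e_j}|y|^{-\lambda-2l-2}
\]
shows by induction on $|\alpha|$ that $y^\alpha|y|^{-\lambda-2l}\in X$ for $l\ge a+|\alpha|$. So $X$ contains $|y|^{-\lambda-2a}Q(y/|y|^2)$ for every polynomial $Q$. The function $|y|^{\lambda+2a}\varphi(y)$ is a continuous function of $y/|y|^2\in\overline{B_{1/r}}$. Approximating it uniformly by polynomials gives the claim.
\end{proof}

\section{Localization arguments}\label{sec:loc}
Let $u$ be a solution in $(\Omega,U)$, and let $B=B_{4\varrho}(x_0)\subset U$ be a ball on which $u$ is bounded. We define
\begin{gather*}
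\mu_B=\int_{\R^n\setminus B}|u(y)|^{p-2}k(y-x_0)\,dy,\qquad
\Phi_B(x)=\int_{\R^n\setminus B}J(u(y))k(x-y)\,dy,\\
G_B(x,t)=\int_{\R^n\setminus B}J(t-u(y))k(x-y)\,dy,\qquad g_B(x,t)=G_B(x,t)+\Phi_B(x).
\end{gather*}
These are finite for $x\in B$, and $\Phi_B$ is smooth in $B$. The first identity below is the localization of \cite[Lemma 3.1]{DKLN25} with a sharp cut-off.

\begin{lemma}\label{lem:loc}
For every test function $\psi$ in $\Omega\cap B_{2\varrho}(x_0)$,
\begin{equation}\label{eq:loc}
\E_B(u,\psi)+\int G_B(x,u(x))\psi\,dx=\int VJ(u)\psi\,dx .
\end{equation}
For $x\in B_{2\varrho}(x_0)$, the function $G_B(x,\cdot)$ is increasing, $g_B(x,0)=0$, and
\begin{equation}\label{eq:g}
\frac{g_B(x,t)}{t}\simeq\mu_B+\varrho^{-sp}|t|^{p-2}\qquad(t\ne0).
\end{equation}
\end{lemma}

\begin{proof}
Splitting the double integral in the weak formulation gives \eqref{eq:loc}. By \eqref{eq:J}, we have $\big(J(t-Y)+J(Y)\big)/t\simeq|t|^{p-2}+|Y|^{p-2}$. Also $|x-y|\simeq|y-x_0|$ for $y\notin B$. Integration gives \eqref{eq:g}.
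\end{proof}

\begin{corollary}\label{cor:weak}
A solution that vanishes on a ball $B\subset\Omega$ satisfies $u\equiv0$.
\end{corollary}

\begin{proof}
By \eqref{eq:loc}, $\Phi_B$ vanishes near the center of $B$. We differentiate there and apply Lemma \ref{lem:riesz} with $a=0$ to the constant sequence $J(u)$.
\end{proof}

Let $0\le\zeta\le1$ be a smooth function with $\zeta=0$ in $B_\varrho(x_0)$ and $\zeta=1$ outside $B_{3\varrho/2}(x_0)$, obtained by rescaling a fixed function. By \eqref{eq:J},
\[
|J(\zeta(x)-\zeta(x+h))+J(\zeta(x)-\zeta(x-h))|\le c\min\{1,|h|/\varrho\}^p .
\]
We remove the set $\{|x-y|<\epsilon\}$ from the double integral, symmetrize, and let $\epsilon\to0$. For all test functions $\psi$ in $B_{2\varrho}(x_0)$ this gives
\begin{equation}\label{eq:barrier}
|\E_B(\zeta,\psi)|\le c\varrho^{-sp}\|\psi\|_{L^1}.
\end{equation}
In the next three statements, $S$ is any positive number with $S\ge\sup_B|u|$.

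\begin{lemma}\label{lem:upper}
There is $c_0=c_0(n,s,p,q)$ with the following property. Let $|t|\le S$, and assume that $t>0$ or $B\subset\Omega$. If $G_B(\cdot,t)\ge c_0\varrho^{-sp}S^{p-1}$ in $B_{2\varrho}(x_0)$, then
\[
\sup_{B_\varrho(x_0)}u\le t+c_0\|V\|_{L^q(B)}^{\frac1{p-1}}\varrho^\kappa S .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\varrho=1$. Put $\phi=t+2S\zeta$ and $f=VJ(u)$. For $h\ge0$, let $\psi=(u-\phi-h)_+$ in $B$ and $\psi=0$ elsewhere. The support of $\psi$ lies in $\overline{B_{3/2}(x_0)}\cap\{u\ge t\}$, which is a compact subset of $\Omega$. So $\psi$ is admissible in \eqref{eq:loc}.

By \eqref{eq:J},
\[
\E_B(u,\psi)-\E_B(\phi,\psi)\ge c^{-1}[\psi]^p_{W^{s,p}(B)} .
\]
Where $\psi>0$, we have $G_B(x,u(x))\ge G_B(x,t)$. For large $c_0$, this term absorbs $\E_B(\phi,\psi)$ by \eqref{eq:barrier}. Therefore
\[
[\psi]^p_{W^{s,p}(B)}\le c\int|f|\psi\,dx .
\]

The assumption on $q$ allows us to choose a finite $\ell>pq'$ with $W^{s,p}(B)\subset L^\ell(B)$. Since $\psi$ vanishes in $B\setminus B_2(x_0)$, we have $\|\psi\|_{L^\ell}\le c[\psi]_{W^{s,p}(B)}$. With $A(h)=|B\cap\{u-\phi>h\}|$, H\"older's inequality gives
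\[
\|\psi\|_{L^\ell}^{p-1}\le c\|f\|_{L^q(B)}A(h)^{\frac1{q'}-\frac1\ell}.
\]
Hence, for $h'>h$,
\[
A(h')\le\Big(\frac{c\|f\|_{L^q(B)}^{1/(p-1)}}{h'-h}\Big)^\ell A(h)^\omega,\qquad \omega=\frac{\ell/q'-1}{p-1}>1 .
\]
By Stampacchia's iteration \cite[Lemme 4.1]{Sta65}, $A$ vanishes at $h=c\|f\|_{L^q(B)}^{1/(p-1)}$. Since $\phi=t$ in $B_1(x_0)$ and $|f|\le|V|S^{p-1}$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:upper}
If $\mu_B>0$, then
\[
|u(x_0)|\le\frac c{\mu_B}\Big(\sup_{B_{2\varrho}(x_0)}|\Phi_B|+\varrho^{-sp}S^{p-1}\Big)+c\|V\|_{L^q(B)}^{\frac1{p-1}}\varrho^\kappa S .
\]
\end{corollary}

\begin{proof}
Let $t$ be the first term on the right. If $t>S$, there is nothing to prove. Otherwise, for large $c$, \eqref{eq:g} shows that Lemma \ref{lem:upper} applies to $u$ and to $-u$.
\end{proof}

Conversely, the potential is small where the solution is small.

\begin{lemma}\label{lem:lower}
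If $B\subset\Omega$ and $\varrho\le1$, then
\[
\inf_{B_{2\varrho}(x_0)}|\Phi_B|\le c\mu_BS+c\big(1+\|V\|_{L^q(B)}\big)\varrho^{-sp}S^{p-1}.
\]
\end{lemma}

\begin{proof}
Denote the infimum by $I$ and suppose that $I>0$. By continuity, after replacing $u$ by $-u$ if necessary, $\Phi_B\ge I$ in $B_{2\varrho}(x_0)$. Let $\phi=2S-3S\zeta$, and let $\psi=(\phi-u)_+$ in $B$ and $\psi=0$ elsewhere. This is a test function in $B_{2\varrho}(x_0)$ with $\psi\le3S$, and $\psi\ge S$ in $B_\varrho(x_0)$.

By monotonicity, $\E_B(u,\psi)\le\E_B(\phi,\psi)$. Now \eqref{eq:loc}, \eqref{eq:g} and \eqref{eq:barrier} give
\[
I\int\psi\,dx\le c\big(\mu_BS+\varrho^{-sp}S^{p-1}\big)\int\psi\,dx+3S^p\|V\|_{L^1(B)} .
\]
We divide by $\int\psi\,dx\ge S|B_\varrho|$ and use $\varrho^{-n/q}\le\varrho^{-sp}$.
\end{proof}

It follows that flatness of $u$ makes all moments small. In the next lemma, $\mu$ and $\Phi$ are formed with the function $u_i$.

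\begin{lemma}\label{lem:moments}
Let $b\ge1$ and $\rho_i\to0$. Let $u_i$ be solutions in balls $D_i=B_{\rho_i^b}(z_i)\subset B_{\rho_i/4}$, with potentials $V_i$. Assume that
\[
\|V_i\|_{L^q(D_i)},\qquad\|u_i\|_{L^\infty(B_8)},\qquad\mu_{B_8},\qquad\|\Phi_{B_8}\|_{C^l(B_1)}
\]
are bounded in $i$ for each $l$. If $\|u_i\|_{L^\infty(B_{\rho_i})}=O(\rho_i^\infty)$, then $D^\alpha\Phi_{B_{\rho_i}}(z_i)=O(\rho_i^\infty)$ for every $\alpha$.
\end{lemma}

\begin{proof}
We drop the index $i$ and write $\Psi=\Phi_{B_\rho}$. The assumptions imply
\begin{equation}\label{eq:Psi}
|D^\alpha\Psi|\le c_\alpha\rho^{-sp-|\alpha|}\quad\text{in }B_{\rho/2}.
\end{equation}
Fix $L>b$ and put $\varrho=\rho^L$. Let $z$ lie in the concentric ball $\frac12D$. For small $\rho$, the ball $B=B_{4\varrho}(z)$ is contained in $D$, and $\mu_B\le c\varrho^{-sp}$. By Lemma \ref{lem:lower}, $\Phi_B(z')=O(\rho^\infty)$ at some point $z'\in\overline{B_{2\varrho}(z)}$. Also
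\[
|\Phi_B(z')-\Psi(z')|\le c\varrho^{-sp}\|u\|_{L^\infty(B_\rho)}^{p-1}=O(\rho^\infty).
\]
With \eqref{eq:Psi} we get $\Psi(z)=O(\rho^{L-sp-1})$, uniformly in $z$. Since $L$ is arbitrary, $\Psi=O(\rho^\infty)$ in $\frac12D$.

Suppose that $D^\alpha\Psi=O(\rho^\infty)$ in $2^{-l}D$. Comparing the gradient with difference quotients of step $\rho^L$ and using \eqref{eq:Psi}, we find
\[
|\nabla D^\alpha\Psi|=O(\rho^\infty)+O(\rho^{L-sp-|\alpha|-2})\quad\text{in }2^{-l-1}D .
\]
The claim follows by induction on $|\alpha|$.
\end{proof}

\section{Self-improvement of the order of vanishing}\label{sec:boot}
We set
\[
\varepsilon=\frac{p-2}{4\lambda},\qquad\theta=\min\Big\{\frac p2,\,1+\varepsilon\kappa\Big\}>1 .
\]
We also fix a number $N_0$ such that
\begin{equation}\label{eq:N0}
N_0\ge\max\Big\{2,\frac{20\lambda}{p-2}\Big\},\qquad N_0\notin\mathbb N,\qquad a:=N_0(p-1)-sp+\tfrac12\in\mathbb N .
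\end{equation}
This is possible because increasing $a$ by one increases $N_0$ by $\frac1{p-1}<1$.

The following step is used both at a point, with $d=|x|$, and at infinity, with $d=1/|x|$.

\begin{lemma}\label{lem:step}
Let $u$ be a solution in $(\Omega,U)$. Let $N\ge N_0$, $H\ge1$, $\Lambda\ge1$ and $0<d<1/H$, and put
\begin{equation}\label{eq:radius}
\varrho=\frac d{8pN}(Hd)^{\varepsilon N},\qquad B=B_{4\varrho}(x).
\end{equation}
Assume that $B\subset U$ and
\begin{gather}
\|V\|_{L^q(B)}\le\Lambda,\qquad\mu_B\ge\frac{d^\lambda}\Lambda,\qquad\sup_B|u|\le2(Hd)^N,\label{eq:step1}\\
\sup_{B_{2\varrho}(x)}|\Phi_B|\le\Lambda N^\lambda\varrho^{-\lambda}d^{-3\lambda}(Hd)^{N(p-1)}.\label{eq:step2}
\end{gather}
Then $|u(x)|\le(H'd)^{\theta N}$, where $H'=H(c_1N^{2\lambda}H^{5\lambda})^{1/N}$ and $c_1=c_1(n,s,p,q,\Lambda)\ge1$.
\end{lemma}

\begin{proof}
We apply Corollary \ref{cor:upper} with $S=2(Hd)^N$. Since
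\[
\varrho^{-sp}\le\varrho^{-\lambda}=(8pN)^\lambda d^{-\lambda}(Hd)^{-N(p-2)/4},
\]
we obtain
\[
|u(x)|\le cN^{2\lambda}H^{5\lambda}(Hd)^{N(p-1)-N(p-2)/4-5\lambda}+c(Hd)^{N(1+\varepsilon\kappa)} .
\]
By \eqref{eq:N0}, the first exponent of $Hd$ is at least $Np/2$. As $Hd<1$, it follows that $|u(x)|\le c_1N^{2\lambda}H^{5\lambda}(Hd)^{\theta N}$.
\end{proof}

Starting from $N_0$ and some $H_0\ge1$, define $N_{i+1}=\theta N_i$ and $H_{i+1}=H_i(c_1N_i^{2\lambda}H_i^{5\lambda})^{1/N_i}$. Then
\[
\log H_{i+1}=\Big(1+\frac{5\lambda}{N_i}\Big)\log H_i+\frac{\log(c_1N_i^{2\lambda})}{N_i}.
\]
Since $N_i$ grows geometrically,
\begin{equation}\label{eq:Hstar}
H_*:=\sup_iH_i<\infty .
\end{equation}

The radius \eqref{eq:radius} is so small that powers of $|y|$ of order $N$ are almost constant on $B$. Precisely, if $d\le|x|$, then $\big||y|-|x|\big|\le|x|/(2pN)$ for $y\in B$. Therefore
\begin{equation}\label{eq:comp}
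\frac12\le\Big(\frac{|y|}{|x|}\Big)^\sigma\le2,\qquad|z|\ge\Big(1-\frac1m\Big)|y|
\end{equation}
for all $y,z\in B$, $0\le\sigma\le pN$ and $2\le m\le pN$.

\subsection{Vanishing at a point}
For $\rho\ge0$ we introduce the polynomials
\[
P_j^\rho(z)=\int_{|y|>\rho}J(u(y))k_j(z,y)\,dy,\qquad\|P_j^\rho\|=\max_{|z|\le1}|P_j^\rho(z)| .
\]
For $\rho>0$ they are the terms of the Taylor series of $\Phi_{B_\rho}$ at the origin. We use $\rho=0$ only when the integrals converge absolutely.

\begin{proposition}\label{prop:boot}
Let $K\ge4$, $L\ge N_0$ and $\rho\in[0,1)$. Let $u$ be a solution in $(\Omega,B_1)$ such that
\begin{gather}
\|V\|_{L^q(B_1)}\le K,\qquad\int_{|y|>1}\frac{|u|^{p-1}}{|y|^{\lambda+a}}\,dy\le K,\qquad\int_{|y|>2/K}\frac{|u|^{p-2}}{(1+|y|)^\lambda}\,dy\ge\frac1K,\label{eq:h1}\\
|u(x)|\le\min\big\{1,(K\max\{|x|,\rho\})^{N_0}\big\}\quad\text{in }B_1,\label{eq:h2}\\
\|u\|_{L^\infty(B_\rho)}+\sum_{j\le pL}\|P_j^\rho\|\le\rho^{pL}.\label{eq:h3}
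\end{gather}
Then $|u(x)|\le(H_*\max\{|x|,\rho\})^L$ in $B_1$. The constant $H_*\ge K$ depends only on $n,s,p,q$ and $K$.
\end{proposition}

\begin{proof}
Suppose that, for some $N\in[N_0,L]$ and $H\ge K$,
\begin{equation}\label{eq:ind}
|u(y)|\le(H\max\{|y|,\rho\})^N\quad\text{in }B_1 .
\end{equation}
We claim that \eqref{eq:ind} also holds with $(\theta N,H')$ in place of $(N,H)$. The proposition then follows by iteration, starting from \eqref{eq:h2}, in view of \eqref{eq:Hstar} and $|u|\le1$.

The claim is clear for $|x|\ge1/H$, since $|u|\le1$. For $|x|<\rho$ it follows from \eqref{eq:h3}, and for $x=0$ from \eqref{eq:h2}. So let $x\ne0$ and $\rho\le d:=|x|<1/H$, and define $B$ by \eqref{eq:radius}. Then $B\subset B_{2/K}$, and hence $\mu_B\ge1/K$. By \eqref{eq:comp}, $\sup_B|u|\le2(Hd)^N$. Thus \eqref{eq:step1} holds, and it remains to verify \eqref{eq:step2}.

Put $\beta=N(p-1)$ and $m=\lfloor\beta-sp+\frac12\rfloor$. By \eqref{eq:N0},
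\[
2\le a\le m\le pN,\qquad\beta-3\lambda\le m-1\le\beta-sp-\tfrac12 .
\]
Let $\chi$ be the indicator function of $\R^n\setminus B$. For $z\in B_{2\varrho}(x)$ we write
\begin{align*}
\Phi_B(z)={}&\int_{B_\rho\setminus B}J(u(y))k(z-y)\,dy+\sum_{j<m}P_j^\rho(z)\\
&+\int_{|y|>\rho}J(u(y))\Big[\chi(y)k(z-y)-\sum_{j<m}k_j(z,y)\Big]dy .
\end{align*}
Note that $\chi(y)k(z-y)\le\varrho^{-\lambda}$. By \eqref{eq:h3}, the first two terms are bounded by $c\varrho^{-\lambda}\rho^m\le c\varrho^{-\lambda}d^{m-1}$.

By \eqref{eq:comp}, Lemma \ref{lem:kernel} applies to the bracket. On $\rho<|y|<1$ we take $\sigma=m-1$ and use $|J(u(y))|\le(H|y|)^\beta$. This part of the integral is at most
\[
4|z|^{m-1}H^\beta\int_{B_1}|y|^{\beta-m+1}\big(m^\lambda|y|^{-\lambda}+\varrho^{-\lambda}\big)dy\le cN^\lambda\varrho^{-\lambda}H^\beta d^{m-1},
\]
because $\beta-m+1-\lambda\ge\frac12-n$. On $|y|\ge1$ we take $\sigma=m$. Since $|z|\le\frac12$, we have $k(z-y)\le2^\lambda|y|^{-\lambda}$ there. By \eqref{eq:h1} and $m\ge a$, this part is at most $cKN^\lambda d^m$.

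Finally, $H^\beta d^{m-1}\le d^{-3\lambda}(Hd)^\beta$. So \eqref{eq:step2} holds with $\Lambda=cK$, and Lemma \ref{lem:step} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
After a translation, a dilation and a normalization, we may assume that $x_0=0$, $\overline{B_8}\subset U$ and $|u|\le1$ in $B_1$. The origin remains accessible, possibly with a larger $b$.

We apply Lemma \ref{lem:moments} to the constant sequence $u$. Since $u$ is flat at the origin and $|z_i|\le\rho_i/4$, dominated convergence gives
\[
\int_{\R^n}J(u(y))(D^\alpha k)(-y)\,dy=\lim_{i\to\infty}D^\alpha\Phi_{B_{\rho_i}}(z_i)=0\quad\text{for every }\alpha .
\]
Thus $P_j^0=0$ for all $j$.

Suppose that $u\not\equiv0$. Then \eqref{eq:h1} and \eqref{eq:h2} hold with $\rho=0$ for some $K$, and \eqref{eq:h3} holds for every $L$. Letting $L\to\infty$ in Proposition \ref{prop:boot}, we find that $u=0$ in $B_{1/H_*}$. Lemma \ref{lem:riesz} now gives $J(u)\equiv0$, a contradiction.
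\end{proof}

\subsection{Vanishing at infinity}
Here we exchange the two variables in Lemma \ref{lem:kernel}.

\begin{proof}[Proof of Theorem \ref{thm:landis}]
We may assume that the equation holds in $\{|x|>\frac12\}$ and that $|u|\le1$ in $\{|x|\ge1\}$. In this proof, constants may depend on $u$ and $V$.

\textbf{Step 1: the moments vanish.} The function
\[
T_j(z)=\int_{\R^n}J(u(y))k_j(y,z)\,dy
\]
is continuous on $\R^n\setminus\{0\}$ and homogeneous of degree $-\lambda-j$. Suppose that $j$ is the first index with $T_j\ne0$. Choose a unit vector $e$ with $T_j(e)\ne0$, and let $B=B_4(Re)$ with $R\to\infty$.

Since $\mu_B$ stays bounded, Lemma \ref{lem:lower} provides points $z_R\in\overline{B_2(Re)}$ at which $\Phi_B$ decays faster than every power of $R$. Fix an integer $m>\lambda+j+1$. Lemma \ref{lem:kernel} gives
\[
\Phi_B(z_R)=\sum_{l<m}T_l(z_R)+O(R^{-m}).
\]
Multiplying by $R^{\lambda+j}$ and letting $R\to\infty$, we get $T_j(e)=0$, a contradiction. So all $T_j$ vanish.

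\textbf{Step 2: the bootstrap.} Suppose that $u\not\equiv0$. Choose $H_0\ge4$ so large that $\int_{B_{H_0/2}}|u|^{p-2}dy>0$ and that
\begin{equation}\label{eq:indinf}
|u(y)|\le(H/|y|)^N\quad\text{for }|y|\ge1
\end{equation}
holds with $(N,H)=(N_0,H_0)$. Assume now that \eqref{eq:indinf} holds for some $N\ge N_0$ and $H\ge H_0$. We show that it holds for $(\theta N,H')$.

Only points with $|x|>H$ matter. Let $d=1/|x|$ and define $B$ by \eqref{eq:radius}. The ball $B$ does not meet $B_{H_0/2}$, so $\mu_B\ge d^\lambda/c$. Together with \eqref{eq:comp}, this gives \eqref{eq:step1}.

Put $\beta=N(p-1)$ and $m=\lfloor\beta\rfloor-n-1$, so that $2\le m\le pN$ and $m\ge\beta-3\lambda$. By \eqref{eq:indinf},
\[
\int_{\R^n}|u|^{p-1}|y|^m\,dy\le cH^\beta ,
\]
with $c$ independent of $N$ and $H$. For $z\in B_{2\varrho}(x)$, Step 1, Lemma \ref{lem:kernel} and \eqref{eq:comp} give
\[
|\Phi_B(z)|\le4|z|^{-m}\big(m^\lambda|z|^{-\lambda}+\varrho^{-\lambda}\big)\int_{\R^n}|u|^{p-1}|y|^m\,dy\le cN^\lambda\varrho^{-\lambda}d^{-3\lambda}(Hd)^\beta .
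\]
This is \eqref{eq:step2}, and Lemma \ref{lem:step} applies.

By iteration and \eqref{eq:Hstar}, $u$ vanishes in $\{|x|>H_*\}$. This contradicts Corollary \ref{cor:weak}.
\end{proof}

\section{The doubling inequality}\label{sec:doub}
Until the end of the proof of Theorem \ref{thm:doub}, all solutions $u$ satisfy \eqref{eq:norm} with a fixed $K$, and constants may depend on $K$. We write $M(r)=\max_{\overline{B_r}}|u|$ and normalize $M(1)=1$.

For $N\ge N_0$, we call $r\in(0,1]$ an \emph{$N$-good radius} if
\[
M(R)\le(R/r)^NM(r)\quad\text{for all }R\in[r,1].
\]
In that case we call $w=u(r\,\cdot)/M(r)$ an \emph{$N$-blow-up}. The radius $1$ is $N$-good. If $R$ is $N$-good, then so is every maximizer of $M(r)r^{-N}$ over an interval $[R',R]$ with $R'>0$.

\subsection{Compactness of blow-ups}
For a blow-up $w$ we abbreviate $\mu=\mu_{B_8}$ and $\Phi=\Phi_{B_8}$, both formed with $w$. Let $b=\lceil N(p-1)-sp+\frac12\rceil$, so that $b=a$ when $N=N_0$. Let $Q$ be the Taylor polynomial of $\Phi$ of degree $b-1$ at the origin.

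\begin{lemma}\label{lem:blow}
An $N$-blow-up $w$ is a solution in $B_{8/r}$, and its potential has $L^q$ norm at most $Kr^{sp-n/q}$. Moreover, $\sup_{B_1}|w|=1$ and
\begin{gather}
|w(y)|\le K\max\{1,|y|\}^N\ \text{ in }B_{8/r},\qquad\int_{|y|>1}\frac{|w|^{p-1}}{|y|^{\lambda+b}}\,dy\le c,\label{eq:growth}\\
\mu\le cr^{-N(p-2)},\qquad\|Q\|_{C^l(B_4)}+\|\Phi\|_{C^l(B_4)}\le c_l(1+\mu).\label{eq:Phibd}
\end{gather}
The constants may depend on $N$.
\end{lemma}

\begin{proof}
We have $M(r)\ge r^N$. Together with \eqref{eq:norm}, this gives the pointwise bound and the bound for $\mu$. The pointwise bound controls the integral over $1<|y|<8/r$, since $N(p-1)-sp-b\le-\frac12$. The remaining part is at most $cM(r)^{1-p}r^{sp+b}\le c$.

By \eqref{eq:growth}, the derivatives of $\Phi$ of each order $l\ge b$ are bounded in $B_4$. Hence $\|\Phi-Q\|_{C^l(B_4)}\le c_l$ for all $l$. Let $|Q|$ attain its maximum over $\overline{B_2}$ at $x_1$. All norms on polynomials of degree less than $b$ are equivalent. So there is $\varrho=\varrho(n,b)\le\frac18$ with $|Q|\ge\frac12|Q(x_1)|$ in $B_{2\varrho}(x_1)$.

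For $B=B_{4\varrho}(x_1)$ we have $\mu_B\le c(1+\mu)$, and $|\Phi_B-Q|\le c$ in $B_{2\varrho}(x_1)$. Lemma \ref{lem:lower} yields $|Q(x_1)|\le c(1+\mu)$, which proves \eqref{eq:Phibd}.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $w_i$ be $N$-blow-ups, possibly of different solutions.
\begin{enumerate}
\item If $\mu_i$ is bounded, a subsequence converges uniformly on $\overline{B_3}$.
\item If $\mu_i\to\infty$, a subsequence converges locally uniformly in $\R^n$ to a polynomial.
\end{enumerate}
Consequently, there is $\delta=\delta(N)>0$ such that every $N$-blow-up satisfies $|w|\ge\frac12$ on some ball of radius $\delta$ contained in $B_1$.
\end{lemma}

\begin{proof}
(1) Let $V_i$ be the potential of $w_i$. By \eqref{eq:loc}, the function $w_i\mathbf 1_{B_8}$ solves a fractional $p$-Laplace equation in $B_4$ with right-hand side
\[
V_iJ(w_i)-G_{B_8}(x,w_i)+J(w_i)\int_{\R^n\setminus B_8}k(x-y)\,dy .
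\]
This is bounded in $L^q(B_4)$ by \eqref{eq:g} and \eqref{eq:Phibd}. Lemma \ref{lem:BLS} gives the claim.

(2) By \eqref{eq:Phibd}, $r_i\to0$. So the domains exhaust $\R^n$, the functions $w_i$ are locally uniformly bounded, and the potentials tend to zero in $L^q$. Along a subsequence, $Q_i/((p-1)\mu_i)$ converges to a polynomial $Q_\infty$.

Fix a ball $B=B_{4\varrho}(x_0)$ and $t\in\R$. All estimates below are uniform for $x\in B_{2\varrho}(x_0)$. Choose $R\ge8$ with $B\subset B_{R/2}$. Then
\begin{align*}
\Phi_B(x)-Q_i(x)={}&\int_{B_R\setminus B}J(w_i)k(x-y)\,dy-\sum_{j<b}\int_{B_R\setminus B_8}J(w_i)k_j(x,y)\,dy\\
&+\int_{|y|>R}J(w_i)\sum_{j\ge b}k_j(x,y)\,dy ,
\end{align*}
and this is bounded in $i$ by \eqref{eq:growth}.

Next, for each large $R$, the set where $|y|\le R$ or $|w_i(y)|\le R$ contributes to $g_B(x,t)$ and to $\mu_i$ an amount that is bounded in $i$. On its complement,
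\[
\big(J(t-w_i(y))+J(w_i(y))\big)k(x-y)=(p-1)\,t\,|w_i(y)|^{p-2}k(y)\big(1+O(R^{-1})\big).
\]
Letting $i\to\infty$ and then $R\to\infty$, we conclude that
\[
\frac{G_B(x,t)}{(p-1)\mu_i}\to t-Q_\infty(x).
\]
If $t>\sup_{B_{2\varrho}(x_0)}Q_\infty$, then $G_B(\cdot,t)\to\infty$ uniformly. Lemma \ref{lem:upper} gives
\[
\limsup_{i\to\infty}\sup_{B_\varrho(x_0)}w_i\le t .
\]
The same argument applies to $-w_i$. Since $x_0$ and $\varrho$ are arbitrary, $w_i\to Q_\infty$ locally uniformly.

By (1) and (2), the $N$-blow-ups form a precompact subset of $C(\overline{B_3})$. They are therefore equicontinuous, and the last assertion follows from $\sup_{B_1}|w|=1$.
\end{proof}

We shall use (2) together with the following fact. If $N\notin\mathbb N$ and a polynomial satisfies $|Q_\infty(x)|\le c|x|^N$ on all of $\R^n$, then it is zero.

\subsection{Proofs of the interior results}
We first bound the order of vanishing below any $N_0$-good radius.

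\begin{proposition}\label{prop:order}
There is $N_1=N_1(n,s,p,q,K)\ge N_0$ such that
\[
M(\sigma R)\ge\sigma^{N_1}M(R)
\]
for every $N_0$-good radius $R$ and every $\sigma\in(0,\frac12]$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $u_i$, $N_0$-good radii $R_i$ and numbers $\sigma_i\le\frac12$ with $M_i(\sigma_iR_i)<\sigma_i^{i^2}M_i(R_i)$. Put $\rho_i=\sigma_i^i$. Then $\rho_i\to0$ and
\[
M_i(\rho_iR_i)\le\rho_i^iM_i(R_i).
\]
Let $r_i$ maximize $M_i(r)r^{-N_0}$ over $[\rho_iR_i,R_i]$, and let $w_i$ be the corresponding $N_0$-blow-up. Since $M_i(r_i)\ge\rho_i^{N_0}M_i(R_i)$, we have $|w_i|\le\rho_i^{i-N_0}$ on the ball of radius $\rho_iR_i/r_i\ge\rho_i$. On the rest of $B_1$, maximality gives $|w_i(x)|\le|x|^{N_0}$. Thus, for large $i$,
\begin{equation}\label{eq:wi}
\|w_i\|_{L^\infty(B_{\rho_i})}=O(\rho_i^\infty),\qquad|w_i(x)|\le\max\{|x|,\rho_i\}^{N_0}\quad\text{in }B_1 .
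\end{equation}

Suppose that $\mu_i\to\infty$ along a subsequence. Lemma \ref{lem:compact}, \eqref{eq:growth} and \eqref{eq:wi} then produce a nonzero polynomial bounded by $K|x|^{N_0}$. This is impossible, because $N_0\notin\mathbb N$. So $\mu_i$ is bounded. We may therefore assume that $w_i\to w$ uniformly on $\overline{B_3}$, with $\sup_{B_1}|w|=1$.

By \eqref{eq:Phibd} and \eqref{eq:wi}, Lemma \ref{lem:moments} applies with $D_i=B_{\rho_i^2}$. It gives
\begin{equation}\label{eq:smallmom}
\int_{|y|>\rho_i}J(w_i)D^\alpha k\,dy=O(\rho_i^\infty)\quad\text{for every }\alpha .
\end{equation}
Hence, for each $L$, condition \eqref{eq:h3} holds with $\rho=\rho_i$ once $i$ is large. Conditions \eqref{eq:h1} and \eqref{eq:h2} hold with a constant independent of $i$, by \eqref{eq:growth}, \eqref{eq:wi} and the last assertion of Lemma \ref{lem:compact}. Proposition \ref{prop:boot} shows that, for each $L\ge N_0$ and all large $i$,
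\[
|w_i(x)|\le(H_*\max\{|x|,\rho_i\})^L\quad\text{in }B_1 ,
\]
where $H_*$ does not depend on $i$ or $L$.

Put $r_*=1/(2H_*)$. Then $w=0$ in $B_{r_*}$. For $j\ge0$ and $L\ge\lambda+j$ we also get
\[
\limsup_{i\to\infty}\int_{\rho_i<|y|<r_*}|w_i|^{p-1}|y|^{-\lambda-j}\,dy\le cH_*^{\lambda+j}2^{\lambda+j-L}.
\]
Letting $L\to\infty$ and using \eqref{eq:smallmom}, we find that $\int_{|y|>r_*}J(w_i)D^\alpha k\,dy\to0$ for every $\alpha$. By \eqref{eq:growth}, Lemma \ref{lem:riesz} applies and gives $w=0$ in $B_3\setminus\overline{B_{r_*}}$. This contradicts $\sup_{B_1}|w|=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doub}]
We may assume that $\sup_{B_1}|u|>0$ and normalize as above. Put $N=\lceil N_1\rceil+\frac12$.

\textbf{Step 1.} We claim that there is $\delta_1>0$ with the following property: whenever $r$ is $N$-good, the interval $[\delta_1r,r/2]$ contains an $N$-good radius.

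If not, there are solutions $u_i$ with $N$-good radii $r_i$ such that $[r_i/i,r_i/2]$ contains no $N$-good radius. The maximum of $M_i(R)R^{-N}$ over $[r_i/i,r_i]$ is then attained in $(r_i/2,r_i]$. Therefore
\begin{equation}\label{eq:gap}
M_i(R)\le(2R/r_i)^NM_i(r_i)\quad\text{for }r_i/i\le R\le r_i .
\end{equation}
Let $R_i$ maximize $M_i(R)R^{-N_0}$ over $[r_i,1]$. This radius is $N_0$-good. After passing to a subsequence, one of two cases occurs.

Suppose first that $r_i/R_i\ge\eta>0$ for all $i$. Proposition \ref{prop:order} gives $M_i(r_i/i)\ge(\eta/i)^{N_1}M_i(r_i)$. Since $N>N_1$, this contradicts \eqref{eq:gap} for large $i$.

Suppose next that $r_i/R_i\to0$. By Lemma \ref{lem:compact}, $|u_i|\ge\frac12M_i(R_i)$ on a ball of radius $\delta(N_0)R_i$ inside $B_{R_i}$. For large $i$, at least half of this ball lies outside $B_{8r_i}$. So the $N$-blow-up $w_i$ at the radius $r_i$ satisfies
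\[
\mu_i\ge\frac1c\Big(\frac{M_i(R_i)}{M_i(r_i)}\Big)^{p-2}\Big(\frac{r_i}{R_i}\Big)^{sp}\ge\frac1c\Big(\frac{R_i}{r_i}\Big)^{N_0(p-2)-sp}\to\infty .
\]
By Lemma \ref{lem:compact}, a subsequence of $w_i$ converges to a nonzero polynomial. By \eqref{eq:growth} and \eqref{eq:gap}, this polynomial is bounded by $c|x|^N$ on $\R^n$. Since $N\notin\mathbb N$, we again have a contradiction.

\textbf{Step 2.} Let $r\le\frac12$. Applying Step 1 repeatedly, starting from the radius $1$, we find an $N$-good radius $\bar r\in[\delta_1r,r]$. By Lemma \ref{lem:compact}, there is a ball of radius $\delta(N)\bar r$ in $B_{\bar r}$ on which
\[
|u|\ge\tfrac12M(\bar r)\ge\tfrac12(\delta_1/2)^NM(2r). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sucp} and Corollary \ref{cor:nodal}]
Let $u\not\equiv0$, let $E\subset\Omega$ be compact, and fix $R>0$ with $8R<\operatorname{dist}(E,\R^n\setminus\Omega)$. By Corollary \ref{cor:weak}, the continuous function $x\mapsto\sup_{B_R(x)}|u|$ is positive on $E$. Hence the functions $u(x+R\,\cdot)$, $x\in E$, satisfy \eqref{eq:norm} with a common $K$.

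By Theorem \ref{thm:doub}, there are $c$ and $N$ with the following property. For all $x\in E$ and $r\le R/2$, the ball $B_r(x)$ contains a ball of radius $r/c$ on which $|u|\ge r^N/c$. In particular, $\int_{B_r(x)}|u|^p\,dy\ge r^{n+Np}/c$, which proves Theorem \ref{thm:sucp}.

Now let $E$ consist of zeros of $u$, and let $l$ be a large integer depending on $c$ and $n$. Divide any sufficiently small cube into $l^n$ congruent subcubes. Then at least one of them misses $E$. This is clear if the concentric cube of half the size misses $E$. Otherwise we use the property above at a point of $E$ in that cube. By iteration, the upper Minkowski dimension of $E$ is at most $\log(l^n-1)/\log l<n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inv}]
For $x\in W$ we have $(-\Delta_p)^su_i(x)=-\int J(u_i(y))k(x-y)\,dy$. Thus $v=J(u_1)-J(u_2)$ and its potential $v*k$ both vanish in $W$. Lemma \ref{lem:riesz}, applied at a point of $W$, gives $u_1=u_2$. The equations now imply $(V_1-V_2)J(u_1)=0$ in $\Omega$. By Corollary \ref{cor:nodal}, $u_1\ne0$ almost everywhere in $\Omega$.
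\end{proof}

\appendix
\section{Two examples}\label{app}
The first example shows that flatness and the vanishing of all moments do not by themselves imply triviality. Let $\omega\ne0$ be a real Schwartz function whose Fourier transform vanishes near the origin, and put
\[
v(y)=|y|^{\lambda-2n}\omega(y/|y|^2).
\]
Then $v$ vanishes to infinite order at the origin, and $v(1+|y|)^{-\lambda}$ is integrable. Each derivative $D^\alpha k$ has the form $|y|^{-\lambda}Q(y/|y|^2)$ with a polynomial $Q$. The substitution $x=y/|y|^2$ gives
\[
\int_{\R^n}v\,D^\alpha k\,dy=\int_{\R^n}\omega Q\,dx=0 .
\]
So the conclusion of Lemma \ref{lem:moments} is not enough for \eqref{eq:sucp}, and the equation has to be used again, as in Section \ref{sec:boot}.

The second example concerns Theorem \ref{thm:landis}. Let $u(x)=(1+|x|^2)^{-\lambda/(2(p-1))}$, so that $u^{p-1}$ is integrable. For $|x|\ge1$, the region $|y-x|<|x|/2$ contributes at most $cu(x)^{p-1}|x|^{-sp}$ to $|(-\Delta_p)^su(x)|$, by the symmetrization used for \eqref{eq:barrier}. The complement contributes at most $cu(x)^{p-1}|x|^{-sp}+c|x|^{-\lambda}$. For $|x|\le1$, $(-\Delta_p)^su$ is bounded. Hence $u$ solves \eqref{eq:main} in $\R^n$ with a bounded potential, and it decays like $|x|^{-\lambda/(p-1)}$.

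\begin{thebibliography}{GRSU20}
\small
\bibitem[BS26]{BS26} D. Berger and R. L. Schilling, preprint on the unique continuation property for nonlocal operators, 2026 (quoted from memory).
\bibitem[BI87]{BI87} B. Bojarski and T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987).
\bibitem[BLS18]{BLS18} L. Brasco, E. Lindgren and A. Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. 338 (2018).
\bibitem[Coz17]{Coz17} M. Cozzi, \emph{Regularity results and Harnack inequalities for minimizers and solutions of nonlocal problems: a unified approach via fractional De Giorgi classes}, J. Funct. Anal. 272 (2017).
\bibitem[dFG92]{dFG92} D. G. de Figueiredo and J.-P. Gossez, \emph{Strict monotonicity of eigenvalues and unique continuation}, Comm. Partial Differential Equations 17 (1992).
\bibitem[DFV22]{DFV22} A. De Luca, V. Felli and S. Vita, \emph{Strong unique continuation and local asymptotics at the boundary for fractional elliptic equations}, Adv. Math. 400 (2022).
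\bibitem[DKLN25]{DKLN25} L. Diening, K. Kim, H.-S. Lee and S. Nowak, \emph{Higher differentiability for the fractional $p$-Laplacian}, Math. Ann. 391 (2025).
\bibitem[FF14]{FF14} M. M. Fall and V. Felli, \emph{Unique continuation property and local asymptotics of solutions to fractional elliptic equations}, Comm. Partial Differential Equations 39 (2014).
\bibitem[GL86]{GL86} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).
\bibitem[GRSU20]{GRSU20} T. Ghosh, A. R\"uland, M. Salo and G. Uhlmann, \emph{Uniqueness and reconstruction for the fractional Calder\'on problem with a single measurement}, J. Funct. Anal. 279 (2020).
\bibitem[GSU20]{GSU20} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020).
\bibitem[GJS25]{GJS25} D. Giovagnoli, D. Jesus and L. Silvestre, \emph{$C^{1+\alpha}$ regularity for fractional $p$-harmonic functions}, arXiv:2509.26565.
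\bibitem[GM14]{GM14} S. Granlund and N. Marola, \emph{On the problem of unique continuation for the $p$-Laplace equation}, Nonlinear Anal. 101 (2014).
\bibitem[Gru26]{Gru26} F. Grube, preprint on a strong-type unique continuation principle for the fractional $p$-Laplacian, 2026 (quoted from memory).
\bibitem[Ian23]{Ian23} A. Iannizzotto, \emph{Monotonicity of eigenvalues of the fractional $p$-Laplacian with singular weights}, Topol. Methods Nonlinear Anal. 61 (2023).
\bibitem[JK85]{JK85} D. Jerison and C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985).
\bibitem[KRZ23]{KRZ23} M. Kar, J. Railo and P. Zimmermann, \emph{The fractional $p$-biharmonic systems: optimal Poincar\'e constants, unique continuation and inverse problems}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem[Man88]{Man88} J. J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988).
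\bibitem[Mer26]{Mer26} C. Mercuri, \emph{Unique continuation, nonexistence and bubbling for the critical $p$-Laplace equation in the plane}, arXiv:2609.34204.
\bibitem[Pra26]{Pra26} H. Prasad, preprint on weak unique continuation for nonlocal equations, 2026 (quoted from memory).
\bibitem[Rie38]{Rie38} M. Riesz, \emph{Int\'egrales de Riemann--Liouville et potentiels}, Acta Sci. Math. (Szeged) 9 (1938).
\bibitem[R\"ul15]{Rul15} A. R\"uland, \emph{Unique continuation for fractional Schr\"odinger equations with rough potentials}, Comm. Partial Differential Equations 40 (2015).
\bibitem[RW19]{RW19} A. R\"uland and J.-N. Wang, \emph{On the fractional Landis conjecture}, J. Funct. Anal. 277 (2019).
\bibitem[Saw84]{Saw84} E. T. Sawyer, \emph{Unique continuation for Schr\"odinger operators in dimension three or less}, Ann. Inst. Fourier 34 (1984).
\bibitem[Sta65]{Sta65} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965).
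\end{thebibliography}

\end{document}
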